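# The minimal time for uniform controllability of transport equations with vanishing viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimal time for null controllability, uniformly in the viscosity, of the one-dimensional transport–diffusion equation with an arbitrary nonvanishing velocity. With a control at the inflow end it is exactly twice the transit time. With a control at the outflow end it is given by an explicit formula. With controls at both ends, or an interior control on the circle, it is given by a constrained equilibrium measure, and equals $1+2/\pi$ times the transit time for constant velocity. In every dimension, under a transversality condition, we prove that the minimal time is strictly larger than the geometric control time. We also prove an upper bound on surfaces of revolution that matches the lower bound of Laurent and Léautaud for their sphere example.

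## 1. Introduction

Let $\mathcal M$ be a closed Riemannian manifold, $X$ a $C^1$ vector field, $q$ a bounded real function and $\omega$ a nonempty open set. We consider

$$y_t+X\cdot\nabla y+qy-\varepsilon\Delta y=\mathbf 1_\omega h, \tag{1}$$

and the boundary control problem on $(0,L)$

$$y_t+a(x)y_x+q(x)y-\varepsilon y_{xx}=0,\qquad y(t,0)=h_0(t),\quad y(t,L)=h_1(t), \tag{2}$$

where $a\in C^1([0,L])$ and $a>0$. Negative velocities reduce to this case by reflection.

The cost $K(T,\varepsilon)$ is the smallest constant such that every $y_0\in L^2$ can be driven to $y(T)=0$ by a control of $L^2$ norm at most $K\|y_0\|_{L^2}$. The problem is to find

$$T_{\rm unif}=\inf\{T:\ \limsup_{\varepsilon\to0}K(T,\varepsilon)<\infty\}.$$

For (2) we call this time $T_{\rm in}$ when $h_1=0$, $T_{\rm out}$ when $h_0=0$, and $T_{\rm both}$ when both controls act. The corresponding inviscid times are $T_0=\int_0^L dx/a$ for (2) and, for (1), the supremum $T_{GCC}$ of the durations of orbit segments of $X$ that avoid $\omega$.

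### Previous results

* **Constant velocity, one control.** Coron and Guerrero [CG] posed the problem and suggested $T_{\rm in}=T_0$ and $T_{\rm out}=2T_0$. Their bounds were improved in [G, Li1, Li2, DE]. Koike and Laheurte [KL] recently proved $T_{\rm in}=2T_0$ and $T_{\rm out}=(2+2\sqrt2)T_0$, using the explicit eigenfunctions and Poisson summation.
* **Variable velocity, one control.** Laurent and Léautaud [LL2] proved upper and lower bounds that do not match. Their upper bounds require $a^2$ to be a smooth nondegenerate single well and $q=a'/2$. The one for $T_{\rm in}$ is at least $8\sqrt2\,L/\min a$.
* **Any dimension.** Guerrero and Lebeau [GL] proved that $T_{\rm unif}$ is finite when $T_{GCC}$ is, and is at least the geometric control time of $\overline\omega$. Laurent and Léautaud [LL1] constructed gradient flows on surfaces of revolution for which $T_{\rm unif}/T_{GCC}$ is arbitrarily large, and asked for upper bounds in that setting.

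To my knowledge, no exact value was known for a variable velocity, for two controls, or for an interior control. Nor was it known whether $T_{\rm unif}>T_{GCC}$ is the rule or the exception.

### New results

For (2), put $V=a^2/4$, $E_0=\min V$ and, with the principal square root,

$$S_x(z)=\int_0^x\operatorname{Re}\sqrt{V(s)-z}\,ds,\qquad Q(z)=S_L(-z)+S_L(0).$$

Thus $Q(E)=\int_0^L(\sqrt{V+E}+\sqrt V)$ for $E\ge0$. For $E\ge E_0$, let

$$x_E=\min\{x: V(x)\le E\},\qquad d(E)=\int_0^{x_E}\sqrt{V-E}.$$

**Theorem 1 (one control).** *For every positive $a\in C^1([0,L])$ and every bounded $q$,*

$$T_{\rm in}=2\int_0^L\frac{dx}{a(x)},\qquad T_{\rm out}=\sup_{E_0\le E\le V(0)}\frac{Q(E)-2d(E)}{E}\ \ge\ 3T_0 .$$

*For outflow control and every $T>2T_0$,*

$$\lim_{\varepsilon\to0}\varepsilon\log K(T,\varepsilon)=\Lambda(T):=\sup_{E_0\le E\le V(0)}\big[Q(E)-2d(E)-TE\big].$$

Let $\sigma_x$ be the measure on $(0,\infty)$ with $\sigma_x((0,E])=\frac1\pi\int_0^x\sqrt{(E-V)_+}$, and let $\sigma=\sigma_L$. The Green potential and the *delay* of a measure $\nu$ on $(0,\infty)$ are

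$$G\nu(z)=\int\log\Big|\frac{E+z}{E-z}\Big|\,d\nu(E),\qquad \mathcal T(\nu)=2\int\frac{d\nu(E)}E .$$

**Theorem 2 (two controls).** *There is exactly one measure $0\le\mu\le\sigma$ such that, for every $x\in[0,L]$, the function $W_x=G\mu+S_x-Q/2$ satisfies*

$$\mu\le\sigma_x\ \text{ on }\{W_x>0\},\qquad \mu\ge\sigma_x\ \text{ on }\{W_x<0\}. \tag{3}$$

*We have $T_{\rm both}=\mathcal T(\mu)$. Moreover $\frac32T_0\le T_{\rm both}\le 2T_0$, and the constant $2$ is optimal. If $a$ is constant, then*

$$T_{\rm both}=\Big(1+\frac2\pi\Big)\frac La .$$

In all three configurations we prove that $K\le e^{-c/\varepsilon}$ above the threshold and $K\ge e^{c/\varepsilon}$ below it, for some $c=c(T)>0$ and all small $\varepsilon$.

**Corollary 3 (interior control).** *Let $\mathcal M$ be a circle. Suppose that $\mathcal M\setminus\omega$ is a finite union of disjoint closed arcs $I_j$ of positive length, on which $X$ does not vanish. Then $T_{\rm unif}=\max_jT_{\rm both}(I_j)$. In particular $\frac32T_{GCC}\le T_{\rm unif}\le2T_{GCC}$.*

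**Theorem 4 (surfaces of revolution).** *Suppose that $\mathcal M\setminus\omega$ is a band $[0,L]\times\mathbb S^1$. Suppose that near this band the metric is $dx^2+R(x)^2d\theta^2$, $X=a(x)\partial_x$ and $q=q(x)$, with $R,a>0$. Put $V_m=a^2/4+m^2/R^2$ and $E_m=\min_{[0,L]} V_m$. Then*

$$T_{\rm both}\le T_{\rm unif}\le\max\Big\{2T_0,\ \sup_{m\ge0}\frac1{2E_m}\int_0^L\Big(\sqrt{V_m+E_m}+\frac a2\Big)dx\Big\}.$$

*In the example of* [LL1, Corollary 1.9] *(a sphere of revolution, $\omega_\delta$ the two polar caps of radius $\delta$, and $a=1$ outside them),*

$$T_{\rm unif}(\omega_\delta)=(\max R)\log(1/\delta)+O(1)\qquad(\delta\to0).$$

Call $p\in\partial\omega$ a *transversal entrance point* if $\omega=\{\rho<0\}$ near $p$, for a $C^1$ function $\rho$ with $X\cdot\nabla\rho(p)<0$.

**Theorem 5 (any dimension, any vector field).** *Let $\gamma_n:[0,T_n]\to\mathcal M\setminus\overline\omega$ be orbit segments of $X$. Suppose that $T_n\to T_*\in(0,\infty)$ and that $\gamma_n(T_n)$ converges to a transversal entrance point. Then $T_{\rm unif}>T_*$.*

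*In particular, $T_{\rm unif}>T_{GCC}$ whenever some longest orbit segment avoiding $\omega$ has positive duration, meets $\overline\omega$ only at its ends, and enters $\omega$ transversally.*

We do not obtain a general formula in dimension two or more, and we do not decide what happens at the threshold times.

### Method

The Blaschke product formed with the eigenvalues acts at low frequency as a pure time delay. By Weyl's law this delay tends to $2T_0$ for every velocity. With two controls the delay is shared between them. The main new tool, Lemma 8, describes this sharing: it splits the Blaschke product into two factors by solving a maximum cut problem. The zeros of one factor converge to $\mu$. No spectral gap is needed, so $V$ may have any number of wells.

Three ideas come from the constant-velocity work [KL]: the Blaschke product as a delay, the reduction to an infinite time horizon, and a test solution whose terms have one sign. The conjugation and the Agmon and Gronwall estimates are used as in [A, LL1]. Constrained Green equilibrium problems, and the splitting of poles into two groups, are familiar from soliton theory [LaLe, KMM].

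## 2. Preliminaries

Throughout, $\varepsilon$ is small and the constants $C,c>0$ do not depend on it. We write $F\lesssim F'$ for $F\le C\varepsilon^{-C}F'$, and $F\asymp F'$ for $cF'\le F\le CF'$. In Sections 2–6 only $\|q\|_\infty$ matters, so $q$ may depend on $\varepsilon$ if it stays bounded.

Let $\mathbb C_+=\{\operatorname{Re}z>0\}$. Its Hardy space $H^2$ has norm $\|b\|^2=\frac1{2\pi}\int|b(i\tau)|^2d\tau$, and $|b(z)|\le\|b\|/\sqrt{2\operatorname{Re}z}$.

### 2.1 Duality

Put $A(x)=\frac12\int_0^xa=S_x(0)$ and $t_x=\int_0^x ds/a$. The substitution $y=e^{A/\varepsilon}w$ turns (2) into $\varepsilon w_t+Pw=0$, where

$$P=-\varepsilon^2\partial_x^2+V+\varepsilon p,\qquad p=q-a'/2 .$$

Let $\lambda_1<\lambda_2<\cdots$ be the Dirichlet eigenvalues of $P$, with real normalized eigenfunctions $\psi_k$. By min-max, $\lambda_k\ge E_0-C\varepsilon+(\pi\varepsilon k/L)^2$. Put

$$\alpha_k=\varepsilon\psi_k'(0),\qquad \beta_k=-\varepsilon e^{-A(L)/\varepsilon}\psi_k'(L).$$

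The coefficients $y_k=\int ye^{-A/\varepsilon}\psi_k$ of a solution of (2), defined by transposition, satisfy

$$y_k'+\lambda_ky_k/\varepsilon=\alpha_kh_0+\beta_kh_1. \tag{4}$$

For finitely supported real sequences $(v_k)$, put

$$u=e^{-A/\varepsilon}\sum v_ke^{-\lambda_kt/\varepsilon}\psi_k,\qquad g_0=\sum v_k\alpha_ke^{-\lambda_kt/\varepsilon},\qquad g_1=\sum v_k\beta_ke^{-\lambda_kt/\varepsilon}.$$

Then $u_t=\varepsilon u_{xx}+(au)_x-qu$ and $g_0=\varepsilon u_x(\cdot,0)$. By the usual duality, $K$ is the best constant in

$$\|u(T)\|_{L^2(0,L)}\le K\|g\|_{L^2(0,T)}. \tag{5}$$

Here $g=g_0$ for inflow control, $g=g_1$ for outflow control, and $g=(g_0,g_1)$ for two controls.

### 2.2 The ordinary differential equation

Let $\phi(x,z)$ solve $(P-z)\phi=0$ with $\phi(0)=0$ and $\varepsilon\phi'(0)=1$. Let $D(z)=\phi(L,z)$. Then $\psi_k=\alpha_k\phi(\cdot,\lambda_k)$. Call a subset of $\mathbb C$ *nonspectral* if $\operatorname{dist}(z,[E_0,\infty))\ge c(1+|z|)$ on it.

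**Lemma 6.** *(a) Uniformly on a nonspectral set,*

$$|\phi(x,z)|\le Ce^{S_x(z)/\varepsilon},\qquad |D(z)|\asymp(1+|z|)^{-1/2}e^{S_L(z)/\varepsilon}.$$

*(b) For fixed $z\notin[E_0,\infty)$ and $0<x<L$, all solutions of $(P-z)Y=0$ satisfy*

$$|Y(x)|+|\varepsilon Y'(x)|\asymp|Y(0)|e^{-S_x(z)/\varepsilon}+|Y(L)|e^{(S_x(z)-S_L(z))/\varepsilon}.$$

*Proof.* Let $\kappa=\sqrt{V-z}$, so that $\operatorname{Re}\kappa\asymp|\kappa|\asymp(1+|z|)^{1/2}$ and $|\kappa'|\le C$. The function $w_\pm=\exp\big(\varepsilon^{-1}\int_0^x(\pm\kappa+r_\pm)\big)$ solves the equation if

$$\varepsilon r_\pm'\pm2\kappa r_\pm=\varepsilon(p\mp\kappa')-r_\pm^2 .$$

Impose $r_+(0)=0$ and $r_-(L)=0$. Duhamel's formula gives $\sup|r_\pm|\le C(\varepsilon+\sup|r_\pm|^2)$ on any interval of existence starting at that endpoint. By continuity, $r_\pm$ exists on $[0,L]$ and is $O(\varepsilon)$. Hence $|w_\pm|\asymp e^{\pm S_x/\varepsilon}$. Part (a) follows from $\phi=(w_+-w_-)/(2\kappa(0)+O(\varepsilon))$.

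For (b), write $Y=c_+w_++c_-w_-$. The left side is comparable to $N_x=|c_+|e^{S_x/\varepsilon}+|c_-|e^{-S_x/\varepsilon}$. Substitute $c_-=Y(0)-c_+$ and $c_+=(Y(L)-c_-w_-(L))/w_+(L)$. The extra terms are $o(N_x)$, because $0<S_x<S_L$. ∎

We also use a Gronwall estimate. Let $\lambda$ be real, and let $\kappa>0$ be any Lipschitz function with $|V+\varepsilon p-\lambda|\le\kappa^2$ and $|\kappa'|\le C_0\kappa$. Then $\mathcal E=\kappa^2\phi^2+(\varepsilon\phi')^2$ satisfies $\mathcal E'\le2(C_0+\kappa/\varepsilon)\mathcal E$, so

$$\kappa(x)|\phi(x,\lambda)|\le e^{C_0L}\exp\Big(\frac1\varepsilon\int_0^x\kappa\Big). \tag{6}$$

The entire function $D$ has order $1/2$ and simple zeros $\lambda_k$. Therefore

$$B(z):=\prod_k\frac{\lambda_k-z}{\lambda_k+z}=\frac{D(z)}{D(-z)}.$$

Differentiating the equation for $\phi$ in $z$ and integrating against $\phi$ gives $\varepsilon^2\phi_x(L,\lambda_k)D'(\lambda_k)=\int\phi(\cdot,\lambda_k)^2=\alpha_k^{-2}$. That is,

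$$-\alpha_k\beta_kB'(\lambda_k)=\frac1{\Omega_k},\qquad \Omega_k:=\varepsilon e^{A(L)/\varepsilon}D(-\lambda_k)>0. \tag{7}$$

In particular, $\alpha_k\beta_k$ has sign $(-1)^{k-1}$.

For a finite sum $f=\sum f_ke^{-\lambda_kt/\varepsilon}$, put $\hat f(z)=\sum f_k/(\lambda_k-z)$. Then $B\hat f\in H^2$ and, by Plancherel's theorem,

$$\|B\hat f\|=\varepsilon^{-1/2}\|f\|_{L^2(0,\infty)},\qquad (B\hat f)(\lambda_k)=-B'(\lambda_k)f_k. \tag{8}$$

### 2.3 Green potentials

In $\mathbb C_+$ we have $G\nu\ge0$ and $\Delta G\nu=-2\pi\nu$, and $G\nu$ vanishes on $i\mathbb R$. The measure $\sigma_x$ is the image of $ds\,d\xi/2\pi$ on $[0,x]\times\mathbb R$ under $\xi^2+V(s)$. Since $\frac1{2\pi}\int_{\mathbb R}\log|1+\zeta/\xi^2|\,d\xi=\operatorname{Re}\sqrt\zeta$, we get

$$G\sigma_x(z)=S_x(-z)-S_x(z),\qquad \mathcal T(\sigma_x)=2t_x. \tag{9}$$

The functions $Q$ and $J_x(z):=S_x(-z)-A(x)$ are harmonic and nonnegative in $\mathbb C_+$.

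If $0\le\nu\le\sigma$, then $G\nu$ is $O(1+|z|^{1/2})$. It is also continuous on $\overline{\mathbb C_+}$, because $G\nu$ and $G(\sigma-\nu)$ are lower semicontinuous and their sum is continuous.

We use the Phragmén–Lindelöf principle in this form: a function that is continuous on $\overline{\mathbb C_+}$, subharmonic inside, $O(1+|z|^{1/2})$ and nonpositive on $i\mathbb R$ is nonpositive.

Let $\nu$ be supported in $[E_0/2,\infty)$. The kernel of $G$ equals $\operatorname{artanh}\frac{2E\operatorname{Re}z}{E^2+|z|^2}$, so, uniformly in $\nu$,

$$G\nu(z)=(1+O(|z|^2))\,\mathcal T(\nu)\operatorname{Re}z\qquad(z\to0). \tag{10}$$

For small $\eta>0$, let $\Gamma_\eta$ be the boundary of $\{\operatorname{Re}z\ge\max(\eta,|\operatorname{Im}z|)\}$, oriented upwards. Both $\Gamma_\eta$ and $-\Gamma_\eta$ are nonspectral. We claim that

$$G\nu(z)\le(1+C\eta^2)\mathcal T(\nu)\operatorname{Re}z,\qquad J_x(z)\le t_x\operatorname{Re}z\qquad(z\in\Gamma_\eta). \tag{11}$$

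On the vertical segment the first bound follows from (10). At $z=rE(1\pm i)$ the kernel is $\frac12\log\frac{1+2r+2r^2}{1-2r+2r^2}$. Its derivative in $r$ is $\frac{2-4r^2}{1+4r^4}\le2$, so the kernel is at most $2r$. For the second bound, if $|\operatorname{Im}\zeta|\le r=\operatorname{Re}\zeta$, then

$$2\big(\operatorname{Re}\sqrt{1+\zeta}\big)^2=|1+\zeta|+1+r\le2(1+r/2)^2 .$$

Apply this with $\zeta=z/V(s)$ and integrate in $s$.

Let $\sigma^\varepsilon=\varepsilon\sum\delta_{\lambda_k}$, so that $|B|=e^{-G\sigma^\varepsilon/\varepsilon}$. By Weyl's law (Dirichlet–Neumann bracketing), $\sigma^\varepsilon\to\sigma$ vaguely. Also $\sigma^\varepsilon((0,E])\le C\sqrt E$.

Consequently, if $0\le\nu^\varepsilon\le\sigma^\varepsilon$ and $\nu^\varepsilon\to\nu$ vaguely, then $G\nu^\varepsilon\to G\nu$ locally uniformly in $\mathbb C_+\setminus[E_0,\infty)$, and

$$\mathcal T(\nu^\varepsilon)\to\mathcal T(\nu),\qquad \sup_{\Gamma_\eta}\frac{|G\nu^\varepsilon-G\nu|}{\operatorname{Re}z}\to0. \tag{12}$$

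For the far part of $\Gamma_\eta$ we used $G\nu^\varepsilon\le G\sigma^\varepsilon\le C|z|^{1/2}$, which follows from Lemma 6(a).

### 2.4 From low-frequency decay to a time delay

Let $\mathcal G_\varepsilon(t)=(4\pi\varepsilon)^{-1/2}e^{-t^2/4\varepsilon}$.

**Lemma 7.** *Let $f\in L^1(\mathbb R)$ have compact support, and let $F(z)=\int f(t)e^{-z(T-t)/\varepsilon}dt$. Let $\ell,r,\eta>0$ with $2\ell\eta\le r^2$. Suppose that $|F(\eta+i\tau)|\le M$ for all $\tau$, and that $|F(\eta+i\tau)|\le Me^{-\ell\eta/\varepsilon}$ for $|\tau|\le r$. Then*

$$|f*\mathcal G_\varepsilon(t)|\le M\varepsilon^{-1/2}e^{-\eta(t-T+\ell-\eta)/\varepsilon}.$$

*Proof.* With $z=\eta+i\tau$, Gaussian integration gives

$$f*\mathcal G_\varepsilon(t)=\frac1{2\pi\varepsilon}\int F(z)e^{(z(T-t)+z^2)/\varepsilon}d\tau .$$

By hypothesis, $|F(z)|e^{-\tau^2/2\varepsilon}\le Me^{-\ell\eta/\varepsilon}$ for every $\tau$. Integrate the remaining factor $e^{-\tau^2/2\varepsilon}$. ∎

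## 3. Splitting the Blaschke product

Call $(b_0,b_1)\in H^2\times H^2$ a *null pair* if $\alpha_kb_0(\lambda_k)+\beta_kb_1(\lambda_k)=0$ for all $k$. Neither component need vanish at any $\lambda_k$. Nevertheless, each is as small as if it vanished on a fixed part of the spectrum.

**Lemma 8.** *There is a factorization $B=B_0B_1$ into two Blaschke products such that every null pair satisfies, for $j=0,1$ and $z\in\mathbb C_+\setminus\{\lambda_k\}$,*

$$|b_j(z)|\le|B_j(z)|\,\max(\|b_0\|,\|b_1\|)\Big[\frac1{\sqrt{2\operatorname{Re}z}}+\Big(\sum_k\frac{2\lambda_k}{|z-\lambda_k|^2}\Big)^{1/2}\Big].$$

On a nonspectral subset of $\{\operatorname{Re}z\ge\eta\}$ we have $|z-\lambda_k|\ge c\lambda_k$, so the bracket is $O(\varepsilon^{-1/2})$ there.

*Proof.* Put $c_k=-\beta_k/\alpha_k$. It has sign $(-1)^k$, and $b_0(\lambda_k)=c_kb_1(\lambda_k)$. Fix $n$, and choose a partition $\{1,\dots,n\}=Z_0\sqcup Z_1$ that maximizes

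$$\mathcal F=\prod_{k\in Z_0}|c_k|^{-1}\prod_{k\in Z_0,\ l\in Z_1}\frac{\lambda_k+\lambda_l}{|\lambda_k-\lambda_l|}.$$

For now let $B_j=\prod_{k\in Z_j}\frac{\lambda_k-z}{\lambda_k+z}$. Define

$$\gamma_k=\frac{c_kB_1(\lambda_k)}{B_0'(\lambda_k)}\quad(k\in Z_0),\qquad \gamma_k=\frac{B_0(\lambda_k)}{c_kB_1'(\lambda_k)}\quad(k\in Z_1).$$

The sign of $\gamma_k$ is that of $c_k(B_0B_1)'(\lambda_k)$, which is positive. Moving $k$ to the other set multiplies $\mathcal F$ by $\gamma_k/2\lambda_k$. By maximality,

$$0<\gamma_k\le2\lambda_k .$$

Let $r_j=b_j/B_j$. For $k\in Z_j$, the residue of $r_j$ at $\lambda_k$ is $\rho_k=\gamma_kr_{1-j}(\lambda_k)$. The function $r_0(z)\overline{r_1(\bar z)}$ is a function of Hardy class $H^1$ divided by $B_0B_1$. Its residue at $\lambda_k$ is $|\rho_k|^2/\gamma_k$. Integrating it over $i\mathbb R$, where $|B_j|=1$, gives

$$\sum_{k\le n}\frac{|\rho_k|^2}{2\lambda_k}\le\sum_{k\le n}\frac{|\rho_k|^2}{\gamma_k}\le\|b_0\|\,\|b_1\|.$$

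Now write $r_j=\tilde r_j+\sum_{k\in Z_j}\rho_k/(z-\lambda_k)$ with $\tilde r_j\in H^2$. The two terms are orthogonal in $L^2(i\mathbb R)$, so $\|\tilde r_j\|\le\|b_j\|$. The Cauchy–Schwarz inequality gives the stated bound for these finite products.

The partition does not depend on the null pair. Let $n\to\infty$ along a subsequence on which each $k$ eventually stays in the same set. The finite products converge because $\sum1/\lambda_k<\infty$. ∎

Fix such a factorization for each $\varepsilon$. Let $\mu^\varepsilon\le\sigma^\varepsilon$ be $\varepsilon$ times the counting measure of the zeros of $B_0$.

## 4. The equilibrium measure

For any $0\le\mu\le\sigma$, the function $W_x$ is continuous and $\Delta W_x=2\pi(\sigma_x-\mu)$ in $\mathbb C_+$. Hence (3) holds if and only if $|W_x|$ is subharmonic. In that case the positive and negative parts $W_x^\pm$ are both subharmonic.

**Proposition 9.** *Exactly one measure $0\le\mu\le\sigma$ satisfies (3) for all $x$, and $\mu^\varepsilon\to\mu$ vaguely.*

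*Proof of uniqueness.* Let $\mu,\tilde\mu$ be two solutions. Put $H=G\mu-G\tilde\mu$, which equals $W_x-\tilde W_x$ for every $x$. Suppose $H(E)>0$ at some $E>0$. There are three cases.

* If $W_0(E)>0$, then $\mu\le\sigma_0=0$ near $E$.
* If $\tilde W_L(E)<0$, then $\tilde\mu\ge\sigma$ near $E$.
* Otherwise $W_0(E)\le0$ and $W_L(E)\ge H(E)$. By continuity, some $x$ has $W_x(E)>0>\tilde W_x(E)$. Then $\mu\le\sigma_x\le\tilde\mu$ near $E$.

In each case $\mu\le\tilde\mu$ near $E$. So $H$ is subharmonic where it is positive, and $H^+$ is subharmonic. The Phragmén–Lindelöf principle gives $H\le0$. By symmetry $H=0$, so $\mu=\tilde\mu$.

*Proof of existence and convergence.* It suffices to show that every subsequential vague limit $\mu$ of $\mu^\varepsilon$ satisfies (3).

*Step 1: null pairs for which Lemma 8 is sharp.* We use a Blaschke–Potapov product. Let $\Theta^{(0)}$ be the $2\times2$ identity matrix, and let

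$$\Theta^{(n)}(z)=\Theta^{(n-1)}(z)\Big(I-\Pi_n+\frac{\lambda_n-z}{\lambda_n+z}\Pi_n\Big).$$

Here $\Pi_n$ is the orthogonal projection onto the line spanned by the nonzero real vector $(\alpha_n,\beta_n)\Theta^{(n-1)}(\lambda_n)$. By Montel's theorem, a subsequence converges to a holomorphic matrix $\Theta$ on $\mathbb C_+$ with

$$\|\Theta(z)\|\le1,\qquad \det\Theta=B,\qquad (\alpha_k,\beta_k)\Theta(\lambda_k)=0\ \text{ for all }k.$$

Let $\Theta_0,\Theta_1$ be its rows. The columns of $\Theta/(1+z)$ are null pairs. So $|\Theta_j(z)|\lesssim|B_j(z)|$ at each nonreal $z\in\mathbb C_+$. Since $|B_0B_1|=|\det\Theta|\le|\Theta_0||\Theta_1|$, the reverse bounds hold too. Thus, off the real axis,

$$\varepsilon\log|\Theta_0|\to-G\mu,\qquad \varepsilon\log|\Theta_1|\to-G(\sigma-\mu). \tag{13}$$

*Step 2: a subharmonic function for each $x$.* Let $Y(\cdot,z)$ be the $\mathbb C^2$-valued solution of $(P-z)Y=0$ with $Y(0)=\Theta_0(z)$ and $Y(L)=e^{-A(L)/\varepsilon}\Theta_1(z)$. If $Y_0$ is the affine function with these boundary values, then

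$$Y=Y_0-(P-z)^{-1}(V+\varepsilon p-z)Y_0 .$$

So $Y$ has at most simple poles at the $\lambda_k$, with residues proportional to $\psi_k$. These residues vanish, because integration by parts gives

$$(\lambda_k-z)\int Y\psi_k=\varepsilon(\alpha_k\Theta_0+\beta_k\Theta_1).$$

Hence, for fixed $0<x<L$, the function

$$U^\varepsilon(z)=\varepsilon\log\big(|Y(x,z)|+|\varepsilon Y'(x,z)|\big)$$

is subharmonic in $\mathbb C_+$.

The resolvent formula gives $\|Y\|_{C^1}\lesssim1/|\operatorname{Im}z|$ for bounded $z$. On a circle $|z-E|=r$ with $E$ real we have $|(z-E)^2-r^2|=2r|\operatorname{Im}z|$. The maximum principle for $((z-E)^2-r^2)Y$ therefore shows that $U^\varepsilon$ is locally bounded above, uniformly in $\varepsilon$.

*Step 3: the limit.* By Lemma 6(b), (13) and (9), off the real axis $U^\varepsilon$ converges to

$$\max\big(-G\mu-S_x,\ -A(L)-G(\sigma-\mu)+S_x-S_L\big)=|W_x|-Q/2 .$$

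A sequence of subharmonic functions that is locally bounded above, and does not tend to $-\infty$, has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function [H, Theorem 4.1.9]. So the continuous function $|W_x|$ is subharmonic. By continuity in $x$, this also holds for $x=0$ and $x=L$. ∎

From now on $\mu$ denotes this measure.

**Lemma 10.** *We have $\mathcal T(\sigma-\mu)\le T_0/2$, and hence $\frac32T_0\le\mathcal T(\mu)\le2T_0$. For $\nu=\mu$ and for $\nu=\sigma$,*

$$G\nu(z)+S_x(z)-A(x)\le(1+C\eta^2)\,\mathcal T(\nu)\operatorname{Re}z\qquad(z\in\Gamma_\eta,\ 0\le x\le L).$$

*Proof.* Let $\nu-\sigma_x=\nu_+-\nu_-$ be the Jordan decomposition. We first show that

$$\mathcal T(\nu_-)\le t_x/2. \tag{14}$$

For $\nu=\sigma$ we have $\nu_-=0$. For $\nu=\mu$, the measure $2\pi(\sigma_x-\mu)=\Delta W_x^+-\Delta W_x^-$ is a difference of positive measures, so $2\pi\nu_-\le\Delta W_x^+$. Thus $W_x^++G\nu_--J_x/2$ is subharmonic.

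On $i\mathbb R$ we have $S_x(z)=S_x(-z)$ and $Q\ge S_x+A(x)$, so $W_x=S_x-Q/2\le J_x/2$ there. The Phragmén–Lindelöf principle gives $G\nu_-\le J_x/2$ in $\mathbb C_+$. Evaluate at $z=E$, divide by $E$ and let $E\downarrow0$. This proves (14). The case $x=L$ is the first assertion.

By (9) and (11), on $\Gamma_\eta$,

$$G\nu+S_x-A(x)=G\nu_+-G\nu_-+J_x\le(1+C\eta^2)\big(\mathcal T(\nu_+)+t_x\big)\operatorname{Re}z .$$

Finally, $\mathcal T(\nu_+)+t_x=\mathcal T(\nu)-t_x+\mathcal T(\nu_-)\le\mathcal T(\nu)$ by (9) and (14). ∎

## 5. Inflow control and two controls

We treat both cases together. For inflow control, take $(\nu^\varepsilon,\nu)=(\sigma^\varepsilon,\sigma)$ and replace $B_0$ by $B$. For two controls, take $(\nu^\varepsilon,\nu)=(\mu^\varepsilon,\mu)$. In both cases $|B_0|=e^{-G\nu^\varepsilon/\varepsilon}$. We show that the threshold is $\mathcal T(\nu)$. Recall that $\mathcal T(\sigma)=2T_0$.

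### 5.1 Upper bound

Let $T>T'>\mathcal T(\nu)$. Take $u,g$ as in (5), and put $N=\|g\|_{L^2(0,\infty)}$.

For inflow control, (8) gives $|\hat g_0|\lesssim N/|B_0|$ on $\Gamma_\eta$. For two controls, (8) shows that $(B\hat g_1,-B\hat g_0)$ is a null pair. Lemma 8 then gives $|\hat g_j|\lesssim N/|B_j|$ on $\Gamma_\eta$ for $j=0,1$.

By the residue theorem, for $t>0$,

$$g(t)=\frac1{2\pi i}\int_{\Gamma_\eta}\hat g(z)e^{-zt/\varepsilon}dz,\qquad u(t,x)=\frac{e^{-A(x)/\varepsilon}}{2\pi i}\int_{\Gamma_\eta}\hat g_0(z)\phi(x,z)e^{-zt/\varepsilon}dz .$$

Fix $\eta$ small. Lemma 6(a), Lemma 10, (11) and (12) give, on $\Gamma_\eta$,

$$|\hat g(z)|+e^{-A(x)/\varepsilon}|\hat g_0(z)\phi(x,z)|\lesssim Ne^{T'\operatorname{Re}z/\varepsilon}.$$

For $\hat g_1$ we used $\mathcal T(\sigma-\mu)\le\mathcal T(\mu)$. Therefore

$$|g(t)|+|u(t,x)|\lesssim Ne^{-\eta(t-T')/\varepsilon}\qquad(t\ge T).$$

The bound on $g$ implies, for small $\varepsilon$,

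$$\|g\|_{L^2(0,\infty)}\le2\|g\|_{L^2(0,T)}. \tag{15}$$

The bound on $u$ then gives $K\le e^{-c/\varepsilon}$.

**Remark 11.** For scalar $g$, the proof of (15) used only (8), (11) and $\limsup\mathcal T(\sigma^\varepsilon)<T$. So, for $T>2T_0$ and small $\varepsilon$, (15) holds for all finite sums $g=\sum f_ke^{-\tilde\lambda_kt/\varepsilon}$ with distinct exponents $\tilde\lambda_k\ge\lambda_k$, uniformly in these exponents.

### 5.2 Lower bound

Let $T<\ell<\mathcal T(\nu)$. By (10) and (12), there is $r>0$ such that $G\nu^\varepsilon(z)\ge\ell\operatorname{Re}z$ for $z\in\mathbb C_+$ with $|z|\le2r$. Choose a small $\eta\le r$ and $t_*\in(-1,0)$ such that $2\ell\eta\le r^2$ and $T-t_*+\eta<\ell$.

Start from the zero state at time $-1$. On $(-1,0)$, take $h_1=0$ and a fixed $h_0\in C_c^\infty(-1,0)$ with $h_0(t_*)=1$. The energy estimate for $y-h_0(t)(1-x/L)$ gives $\|y(0)\|_{L^2}\le C$. On $(0,T)$, drive this state to zero with a control of norm at most $CK$.

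The whole control takes zero to zero. By (4), the functions

$$b_j(z)=\int_{-1}^Th_j(t)e^{-z(T-t)/\varepsilon}dt$$

form a null pair, of norm at most $C(1+K)$. Hence

$$|b_0(z)|\lesssim(1+K)e^{-G\nu^\varepsilon(z)/\varepsilon}\qquad(\operatorname{Re}z=\eta).$$

For two controls this is Lemma 8. For inflow control it holds because $b_1=0$, so that $B$ divides $b_0$.

Lemma 7 now gives $|h_0*\mathcal G_\varepsilon(t_*)|\le(1+K)e^{-c/\varepsilon}$. On the other hand, since $t_*<0$,

$$h_0*\mathcal G_\varepsilon(t_*)=1+o(1)+O(Ke^{-c/\varepsilon}).$$

Thus $K\ge e^{c'/\varepsilon}$. We have proved $T_{\rm in}=2T_0$ and $T_{\rm both}=\mathcal T(\mu)$.

### 5.3 End of the proof of Theorem 2

Let $V$ be constant. On $(V,\infty)$ we have $d\sigma=L\,dE/(2\pi\sqrt{E-V})$. We claim that

$$d\mu=\frac12\,d\sigma+\frac{L\sqrt V}{\pi^2}\,\frac{dE}{\sqrt{E^2-V^2}} .$$

This measure is at most $\sigma$, because $\pi\sqrt2>4$. Integrate in $z$ the identity

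$$\int_V^\infty\frac{2E}{E^2-z^2}\,\frac{dE}{\sqrt{E^2-V^2}}=\frac\pi{\sqrt{V^2-z^2}} .$$

It follows that the Green potential of $dE/\sqrt{E^2-V^2}$ is $\pi\operatorname{Re}\arcsin(z/V)$, which equals $\pi^2/2$ on $[V,\infty)$. On this half-line we therefore have $G\mu=Q/2$ and $S_x=0$. So $W_x$ vanishes on the support of $\sigma$, and (3) holds. This proves the claim. Finally,

$$\mathcal T(\mu)=T_0+\frac L{\pi\sqrt V}=\Big(1+\frac2\pi\Big)T_0 .$$

It remains to show that the constant $2$ is optimal. For any $a$ and $E>0$,

$$W_x(E)\le G\sigma(E)+S_x(E)-Q(E)/2\le L\sqrt{2E}+A(x)-A(L).$$

Fix $x\in(0,L)$. Keep $a$ fixed on $[0,x]$ and let it increase to $+\infty$ on $(x,L]$. Then $A(L)\to\infty$ and $T_0\to t_x$. By (3), $\mu\ge\sigma_x$ on intervals that exhaust $(0,\infty)$. So $\mathcal T(\mu)/T_0\to2$. ∎

## 6. Outflow control

Now $g=g_1$. Put $b=B\hat g_1$. By (7), (8) and Lemma 6(a),

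$$v_k=\Omega_k\alpha_kb(\lambda_k),\qquad \Omega_k\asymp\varepsilon\lambda_k^{-1/2}e^{Q(\lambda_k)/\varepsilon}. \tag{16}$$

Fix $\delta>0$. Constants in this section may depend on $\delta$.

### 6.1 Upper bound

Let $E=\lambda_k+\delta$, which exceeds $E_0$ for small $\varepsilon$. Let $\Phi(x)=\int_{\min(x,x_E)}^{x_E}\sqrt{V-E}$. Agmon's identity reads

$$\int|\varepsilon(e^{\Phi/\varepsilon}\psi_k)'|^2+\int(V+\varepsilon p-\lambda_k-\Phi'^2)e^{2\Phi/\varepsilon}\psi_k^2=0 .$$

The coefficient in the second integral is at least $\delta/2$ on $(0,x_E)$. On $(x_E,L)$ it is at least $-\lambda_k$, and there $\Phi=0$. Hence $\|e^{\Phi/\varepsilon}\psi_k\|_{L^2}^2\le C\lambda_k$. Since $\Phi+A\ge d(E)$,

$$\|e^{-A/\varepsilon}\psi_k\|_{L^2}\le C\lambda_k^{1/2}e^{-d(\lambda_k+\delta)/\varepsilon}.$$

The trace inequality on $(0,\varepsilon)$ and the eigenvalue equation give $|\alpha_k|\lesssim\lambda_k\|e^{-A/\varepsilon}\psi_k\|_{L^2}$.

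Let $T>2T_0$. By (8) and Remark 11, $|b(\lambda_k)|\lesssim\|g\|_{L^2(0,T)}$. So (16) yields

$$K\lesssim\sum_k\lambda_k^2\exp\frac{Q(\lambda_k)-2d(\lambda_k+\delta)-T\lambda_k}\varepsilon .$$

We have $0\le Q'\le T_0$ on $(0,\infty)$, and $d=0$ on $[V(0),\infty)$. So $\Lambda(T)$ is also the supremum over all $E\ge E_0$, and each numerator above is at most $\Lambda(T)+T\delta$.

For $\lambda_k$ above a fixed large constant, the numerator is at most $\Lambda(T)-T\lambda_k/2$. There are only $O(1/\varepsilon)$ other terms. Letting $\varepsilon\to0$ and then $\delta\to0$ gives $\limsup\varepsilon\log K\le\Lambda(T)$.

### 6.2 Lower bound

Let $T>0$, and let $B^{(n)}$ be the product of the first $n$ factors of $B$. Choose $v_1,\dots,v_n$ so that

$$\hat g_1(z)=\frac1{(\lambda_1+z)B^{(n)}(z)} .$$

This is possible because the right side vanishes at infinity and has only the simple poles $\lambda_1,\dots,\lambda_n$. Then $\|g_1\|_{L^2(0,\infty)}\le C$ and $b(\lambda_k)\ge0$ for all $k$. Also $b(\lambda_k)\to1/(\lambda_1+\lambda_k)$ as $n\to\infty$.

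By (16), the flux at the unobserved end is a sum of nonnegative decreasing terms:

$$g_0(t)=\sum_k\Omega_k\alpha_k^2\,b(\lambda_k)e^{-\lambda_kt/\varepsilon}.$$

Multiplying the equation for $u$ by $u$, and then by $(t-T)u_{xx}$, gives

$$\int_T^{T+\delta}(t-T)\|u_{xx}\|_{L^2}^2\,dt\lesssim\|u(T)\|_{L^2}^2 .$$

Hence $g_0(T+\delta)\lesssim\|u(T)\|_{L^2}\le CK$. Keep one term of the sum and let $n\to\infty$. For every $k$ we obtain

$$\lambda_k^{-3/2}\alpha_k^2\,e^{(Q(\lambda_k)-(T+\delta)\lambda_k)/\varepsilon}\lesssim K. \tag{17}$$

Fix $E\in[E_0,V(0)]$, so that $V(x_E)=E$. Let $\varphi\in C_c^\infty(0,L)$ be an $L^2$-normalized bump at scale $\sqrt\varepsilon$, supported within $\sqrt\varepsilon$ of $x_E$. Then $\|(P-E)\varphi\|_{L^2}=O(\sqrt\varepsilon)$.

At least half the mass of $\varphi$ therefore lies on eigenvalues $\lambda_k=E+O(\sqrt\varepsilon)$, and there are $O(1/\varepsilon)$ of these. One of them has $|\langle\varphi,\psi_k\rangle|\ge c\sqrt\varepsilon$. So $|\psi_k(x)|\ge c\sqrt\varepsilon$ at some point $x=x_E+O(\sqrt\varepsilon)$.

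Apply (6) with $\kappa^2=|V-E|+\delta$, and recall that $\psi_k=\alpha_k\phi(\cdot,\lambda_k)$. This gives

$$\varepsilon\log|\alpha_k|\ge-d(E)-L\sqrt\delta-o(1).$$

Insert this in (17), and let $\varepsilon\to0$ and then $\delta\to0$. Taking the supremum over $E$, we get $\liminf\varepsilon\log K\ge\Lambda(T)$ for every $T>0$.

### 6.3 The threshold

For $0\le w\le1$ we have $\sqrt{1+w}+1-2\sqrt{1-w}\ge3w/2$. Taking $w=E_0/V$ gives

$$Q(E_0)-2d(E_0)\ge\int_0^L\big(\sqrt{V+E_0}+\sqrt V-2\sqrt{V-E_0}\big)\ge3T_0E_0 .$$

So the supremum in the formula for $T_{\rm out}$ is at least $3T_0$, and Section 6.1 applies to every larger $T$. The function $\Lambda$ is positive below that supremum and negative above it. This completes the proof of Theorem 1. ∎

## 7. Interior control

### 7.1 Passing between boundary and interior control

Let $\mathcal D=\mathcal M\setminus\omega$ be as in Corollary 3 or Theorem 4. Let $\mathcal D'$ be obtained by slightly lengthening the arcs or the band. Boundary control here means Dirichlet control on the whole boundary.

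**(i)** *If (1) has cost $K$, then the boundary control cost on $\mathcal D$ is $\lesssim1+K$.*

To see this, extend $y_0$ by zero, control it in $\mathcal M$, and take the trace of the solution on $\partial\mathcal D$. The energy estimate bounds this trace in $L^2$ by $C\varepsilon^{-1/2}(1+K)\|y_0\|$.

**(ii)** *If the boundary control cost on $\mathcal D'$ is exponentially small, then the cost of (1) is bounded.*

Let $y^1$ be the controlled solution on $\mathcal D'$ and $y^2$ the free solution on $\mathcal M$, both starting from $y_0$. Let $\chi$ be a cutoff supported in the interior of $\mathcal D'$ and equal to $1$ near $\mathcal D$. Set

$$y=\chi y^1+(1-\chi)(1-t/T)y^2 .$$

Then $y(0)=y_0$ and $y(T)=0$. If $\mathcal L$ is the operator in (1), then

$$\mathcal Ly=[\mathcal L,\chi]\big(y^1-(1-t/T)y^2\big)-(1-\chi)y^2/T,$$

which is supported in $\omega$. By transposition, the space-time $L^2$ norm of $y^1$ is at most $C\|y_0\|+C\varepsilon^{-C}\|h\|\le C\|y_0\|$, where $h$ is its boundary control. The interior energy estimate gives the same bound for $\varepsilon\nabla y^1$ on $\operatorname{supp}\chi$. So $\|\mathcal Ly\|_{L^2}\le C\|y_0\|$.

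### 7.2 Proof of Corollary 3

By (i), (ii) and Section 5, it suffices to show that $T_{\rm both}(I^n)\to T_{\rm both}(I)$ when arcs $I^n$ decrease to $I$.

The equilibrium measures $\mu_n$ of $I^n$ are dominated by the measure $\sigma$ of $I^1$. Any subsequential vague limit $\mu$ is dominated by the measure $\sigma$ of $I$. For $x\in I$, the corresponding functions $W_x$ are locally uniformly bounded and converge off the real axis. So the limit $|W_x|$ is subharmonic. By Proposition 9, $\mu$ is the equilibrium measure of $I$. By domination, $\mathcal T(\mu_n)\to\mathcal T(\mu)$. ∎

### 7.3 Proof of Theorem 4

On the band, expand $y=R^{-1/2}\sum_ny^{(n)}(t,x)e^{in\theta}$. Each $y^{(n)}$ solves an equation of the form (2), with

$$P=-\varepsilon^2\partial_x^2+V_m+\varepsilon p,\qquad m=\varepsilon|n|.$$

Here $p$ is bounded and independent of $n$, and the weight $A$ is unchanged. The mode $n=0$ and (i) give the lower bound.

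For the upper bound, note that (5)–(8) hold for each mode. The eigenvalues increase with $m$. So, by Remark 11, (15) holds uniformly in $m$ when $T>2T_0$.

By (7), the function $B\hat g_0\hat g_1$ has residue $-v_k^2/\Omega_k$ at $\lambda_k$. Hence

$$\sum_k\frac{v_k^2}{\Omega_k}=\frac1{2\pi}\int(B\hat g_0\hat g_1)(i\tau)\,d\tau\le\frac4\varepsilon\|g\|^2_{L^2(0,T)} .$$

Since $A\ge0$, it follows that the cost of the mode satisfies $K^2\lesssim\sup_k\Omega_ke^{-2T\lambda_k/\varepsilon}$.

Apply (6) with $\lambda=-\lambda_k$ and $\kappa^2=V_m+\lambda_k+\varepsilon\|p\|_\infty$. Uniformly in $m$ and $k$, this gives

$$\Omega_k\le C\exp\Big(\frac1\varepsilon\int_0^L\big(\sqrt{V_m+\lambda_k}+a/2\big)\Big).$$

The function $\lambda\mapsto\int_0^L\sqrt{V_m+\lambda}-2T\lambda$ is decreasing, and $\lambda_k\ge E_m-C\varepsilon$. Thus

$$K^2\lesssim\exp\frac1\varepsilon\Big[\int_0^L\big(\sqrt{V_m+E_m}+a/2\big)-2TE_m\Big].$$

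If $T$ exceeds the bound in Theorem 4, this is exponentially small, uniformly in $m$. That bound depends continuously on the band, since the expression under the supremum is jointly continuous and is $O(1/m)$. So (ii) proves the upper bound.

Now consider the sphere example, in which $R$ has a unique maximum $R_*$. For each fixed $m>0$ and small $\delta$, [LL1, Corollary 1.9] states that

$$T_{\rm unif}\ge\frac{m\log(1/\delta)-C}{E_m},\qquad E_m=\frac14+\frac{m^2}{R_*^2}.$$

The choice $m=R_*/2$ gives $T_{\rm unif}\ge R_*\log(1/\delta)-C$.

Conversely, $\int dx/R=2\log(1/\delta)+O(1)$ over the band. So the integral in Theorem 4 is at most $2m\log(1/\delta)+C(1+m)$. Since $E_m\ge\max(1/4,m/R_*)$, we get $T_{\rm unif}\le R_*\log(1/\delta)+C$. ∎

## 8. Proof of Theorem 5

We show that, at distance of order $\delta$ upstream of a transversal entrance point, a limit of uniformly controlled solutions must vanish during a final time interval of length $c\sqrt\delta$. Transport over that distance takes only time $O(\delta)$.

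**Step 1: a weight.** Let $p=\lim\gamma_n(T_n)$, and let $\varphi_t$ be the flow of $X$. The starting points $\gamma_n(0)$ converge to $p'=\varphi_{-T_*}(p)$. We have $p'\ne p$, because orbits starting near $p$ enter $\omega$ after a short time.

Choose a small neighbourhood $U$ of $p$ with $p'\notin\overline U$. After multiplying $\rho$ by a small positive constant, we may assume $|\nabla\rho|^2+X\cdot\nabla\rho\le0$ in $U$. Take $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ near $p$. For small $\delta>0$, set

$$\Phi=\min(\rho_+,\delta\chi)\ \text{ in }U,\qquad \Phi=0\ \text{ elsewhere}.$$

This Lipschitz function vanishes on $\omega$. Almost everywhere its gradient is $0$, $\nabla\rho$ or $\delta\nabla\chi$. Hence, with $C$ independent of $\delta$,

$$|\nabla\Phi|\le C,\qquad |\nabla\Phi|^2+X\cdot\nabla\Phi\le C\delta. \tag{18}$$

By transversality, there is $C_1$ such that, for all small $\delta$, we have $\Phi=\delta$ on some neighbourhood $O$ of $\varphi_{-C_1\delta}(p)$.

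**Step 2: decay at frequencies above $\sqrt\delta$.** Suppose that $K(T,\varepsilon)$ is bounded along a sequence $\varepsilon\to0$. Fix $y_0$ vanishing on $U$, and let $y^\varepsilon$ be solutions driven to zero by bounded controls. They are bounded in $L^\infty(0,T;L^2)$. Put

$$Y(z)=\int_0^Ty^\varepsilon(t)e^{-z(T-t)/\varepsilon}dt .$$

Since $y^\varepsilon(T)=0$, for $z=i\tau$ we have

$$(-\varepsilon^2\Delta+\varepsilon X\cdot\nabla+\varepsilon q-i\tau)Y=H,$$

where $H$ is bounded in $L^2$ and vanishes wherever $\Phi\neq0$.

Let $Z=e^{\Phi/\varepsilon}Y$, and multiply the equation by $e^{2\Phi/\varepsilon}\overline Y$. With $L^2(\mathcal M)$ norms, the real and imaginary parts are

$$\|\varepsilon\nabla Z\|^2-\int\big(|\nabla\Phi|^2+X\cdot\nabla\Phi-\varepsilon q+\tfrac\varepsilon2\operatorname{div}X\big)|Z|^2=\operatorname{Re}\int H\overline Z,$$

$$\operatorname{Im}\int(X+2\nabla\Phi)\cdot\varepsilon\nabla Z\ \overline Z-\tau\|Z\|^2=\operatorname{Im}\int H\overline Z .$$

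Suppose $\varepsilon\le\delta$ and $\|H\|<\delta\|Z\|$. By (18), the first identity gives $\|\varepsilon\nabla Z\|\le C\sqrt\delta\,\|Z\|$. The second then gives $|\tau|\le r:=C_2\sqrt\delta$, where $C_2$ does not depend on $\delta$, $T$ or $y_0$. Therefore

$$\|Y(i\tau)\|_{L^2(O)}\le C\delta^{-1}e^{-\delta/\varepsilon}\qquad(|\tau|>r).$$

**Step 3: the limit vanishes early.** Take $\zeta\in C_c^\infty(O)$. Let $f^\varepsilon(t)=\int y^\varepsilon(t)\zeta$ on $(0,T)$, extended by zero, and let $F(z)=\int Y(z)\zeta$. For some $M$ independent of $\varepsilon$, we have $|F|\le M$ on $\overline{\mathbb C_+}$, and $|F(i\tau)|\le Me^{-\delta/\varepsilon}$ for $|\tau|>r$.

Let $0<\eta\le r$ and $|\tau|\le r$. Seen from $\eta+i\tau$, the set $\{i\tau':|\tau'|>r\}$ has harmonic measure at least $\pi^{-1}\arctan(\eta/r)\ge\eta/4r$. The two-constants theorem gives

$$|F(\eta+i\tau)|\le Me^{-\ell\eta/\varepsilon},\qquad \ell=\frac\delta{4r}=\frac{\sqrt\delta}{4C_2}.$$

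Apply Lemma 7 with $\eta$ arbitrarily small. It shows that $f^\varepsilon*\mathcal G_\varepsilon\to0$ locally uniformly on $(T-\ell,\infty)$. So every weak limit $y$ of $y^\varepsilon$ vanishes on $O$ for $t\in(0,T)$ with $t>T-\ell$.

**Step 4: conclusion.** Fix $\delta$ so small that $C_1\delta<\min(\ell/4,T_*/2)$, and take $T=T_*+\ell/2$. Fix $n$ so large that, with $t_n=T_n-C_1\delta>0$,

$$\gamma_n(0)\notin\overline U,\qquad \gamma_n(t_n)\in O,\qquad T-\ell<t_n<T .$$

Choose $y_0$ continuous, zero on $U$, and positive at $\gamma_n(0)$.

If the cost were bounded along a sequence, a weak limit $y$ would solve $y_t+X\cdot\nabla y+qy=\mathbf 1_\omega h$ with initial value $y_0$. The source vanishes near the compact segment $\gamma_n$. By the method of characteristics, $y>0$ almost everywhere near $(t_n,\gamma_n(t_n))$. This contradicts Step 3.

Hence $K(T,\varepsilon)\to\infty$. Since $K$ is nonincreasing in $T$, we conclude that $T_{\rm unif}\ge T_*+\ell/2>T_*$. ∎
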